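# Type-II terms in the level densities of quadratic L-functions over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bui, Florea and Keating verified the Ratios Conjecture prediction for the one- and two-level densities of the hyperelliptic ensemble for prime sums of length $N<4g$, where no Type-II terms occur. We prove the full prediction, with a power saving, beyond $4g$. It holds for odd $q\ge125$ for the one-level density and odd $q>1154$ for the two-level density. The previous thresholds were $2^{340}$ and $2^{8076}$. We also prove the $K$-th moment conjecture ($K\geq4$) for $q>4^K$, with the conjecturally optimal error exponent when $q\ge\max(16^K,K^{12})$. The main tool is a new bound for twisted Betti numbers of braid groups.

## 1. Introduction

### 1.1 The prediction

Fix an odd prime power $q$. Let $g$ be large, $d=2g+1$ and $X=q^d$. Let $\mathbb E$ be the average over the set $\mathcal H$ of monic squarefree $D\in\mathbb F_q[T]$ of degree $d$. Define $\Theta_D\in\mathrm{USp}(2g)$ by $L(s,\chi_D)=\det(1-q^{1/2-s}\Theta_D)$. Following [BFK], put
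$$I_n(N;\alpha)=\mathbb E\sum_{\deg(f_1\cdots f_n)\le N}\ \prod_{i=1}^n\frac{\Lambda(f_i)\chi_D(f_i)}{|f_i|^{1/2+\alpha_i}} .$$
All polynomials are monic.

Fix $K,Q\ge0$, not both zero. For $x=(x_1,\dots,x_K)$ and $y=(y_1,\dots,y_Q)$ set
$$F(\Theta)=\frac{\prod_i\det(1-x_i\Theta)}{\prod_j\det(1-y_j\Theta)},\qquad G(x,y)=\frac{\prod_{i,j}(1-x_iy_j)}{\prod_{i\le j}(1-x_ix_j)\prod_{i<j}(1-y_iy_j)}.$$
For a prime $P$ write $p=|P|$, and write $z_P=z^{\deg P}$ for any variable $z$. Put
$$f_P^\pm=\frac{\prod_j(1\mp y_{j,P}/\sqrt p)}{\prod_i(1\mp x_{i,P}/\sqrt p)},\qquad E_P=\frac{f_P^++f_P^-}2-1,\qquad O_P=\frac{f_P^+-f_P^-}2,$$
$$\mathcal T_P=1+\frac{E_P}{1+1/p},\qquad G_P=G\Big(\frac{x_P}{\sqrt p},\frac{y_P}{\sqrt p}\Big),\qquad \mathcal A=\prod_P\frac{\mathcal T_P}{G_P},\qquad \mathcal T=G\mathcal A .$$
The Ratios Conjecture [CFZ, AK] predicts that $\mathbb EF$ is close to
$$\mathcal R(x,y)=\sum_{S\subset\{1,\dots,K\}}x_S^{2g}\,\mathcal T(x^S,y).$$
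Here $x_S=\prod_{i\in S}x_i$, and $x^S$ is $x$ with $x_i$ inverted for $i\in S$.

For $K=Q=n$ define
$$\mathcal I_N(\Phi)=\frac1{2\pi i}\oint_{|u|=q^{-1/8}}\Big(\prod_ix_i\partial_{x_i}\Big)\Phi\,\Big|_{x_i=y_i=uq^{-\alpha_i}}\frac{du}{u^{N+1}(1-u)}.$$
Then $I_n(N;\alpha)=\mathcal I_N(\mathbb EF)$, and the prediction is $\mathcal I_N(\mathcal R)$. The terms with $|S|=0,1,2$ are those of Type 0, I and II. For $n=2$ and $u_i=uq^{-\alpha_i}$, the Type-II term of the derivative is
$$\frac{(u_1u_2)^{2g}(1-u_1/u_2)(1-u_2/u_1)\,\mathcal A(u_1^{-1},u_2^{-1},u_1,u_2)}{(1-u_1^{-2})(1-u_2^{-2})(1-u_1u_2)(1-u_1^{-1}u_2^{-1})}.$$
This is the conjectural term $R_4$ of [BFK].

### 1.2 Previous results

* **The range $N<4g$.** For primes $q\equiv1\bmod 4$, [BFK] proves the prediction for $n\le2$, with error $O(N^2q^{N/2-2g}+Nq^{-g/2})$. The works [Ru, ERR, BF] have the same barrier.
* **Moments.** Bergström–Diaconu–Petersen–Westerland [BDPW] and Miller–Patzt–Petersen–Randal-Williams [MPPRW] prove the $K$-th moment conjecture for $q>4^{34(K+1)}$, with error $O(4^{g(K+1)}X^{-1/68})$. Without a largeness condition on $q$, the conjecture is known for $K\le3$, and its leading terms are known for $K=4$; see [Fl].
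* **Ratios.** Wang [W] obtains error $O(X^{-1/84})$ for $q\ge2^{12+1/\delta}$, where $1/\delta=2016(K+Q)$, with denominators at distance $q^{-\delta}$ from the critical line. For the two-level density this needs $q\ge2^{8076}$, and Cauchy's formula then reaches $N/g$ of order $q^{1/8064}$.
* **One-level density.** Lalín, Lee, Oliver and Pozdnyakov [LLOP] reach $N<2vg$ for $q>2^{34(6+2v)}$. Passing $4g$ thus needs $q>2^{340}$.

### 1.3 New results

Define
$$\sigma_n(q)=\sup_{0<\varrho<1}\frac{\log\sqrt q-\log\max\big\{\big(\frac{1+\varrho}{1-\varrho}\big)^n,\ q^{1/4}\big\}}{\log(1/\varrho)}.$$

**Theorem 1.** Let $q$ be odd, $n\ge1$ and $\operatorname{Re}\alpha_i=O(1/g)$.

(a) We have
$$I_n(N;\alpha)=\mathcal I_N(\mathcal R)+O\big((Xq^N)^\varepsilon(X^{-1/4}+q^{N/2}X^{-1})\big).$$

(b) For each $\sigma<\sigma_n(q)$ there is $\delta>0$ such that, uniformly for $N\le\sigma d$,
$$I_n(N;\alpha)=\mathcal I_N(\mathcal R)+O(X^{-\delta}).$$

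Part (a) extends [BFK], up to the $\varepsilon$, to all $n$ and all odd $q$. Part (b) goes past $4g$:

* $\varrho=(\sqrt5-1)/2$ gives $\sigma_1(q)>2$ for $q>((1+\sqrt5)/2)^{10}=122.99\ldots$
* $\varrho=\sqrt2-1$ gives $\sigma_2(q)>2$ for $q>(1+\sqrt2)^8=1153.99\ldots$
* $\varrho=1-2eq^{-1/(2n)}$ gives $\sigma_n(q)\ge(1+o(1))\frac n{2e}q^{1/(2n)}$ as $q\to\infty$.

So the two-level formula, including its Type-II term, holds for $N/g$ up to order $q^{1/4}$. The $\operatorname{Im}\alpha_i$ are unrestricted, so the theorem also evaluates each $\mathbb E\prod_i\operatorname{tr}\Theta_D^{k_i}$ with $k_i\geq1$ and $\sum k_i\le\sigma d$. Below the stated thresholds we do not pass $4g$.

Put $\kappa=K+Q$ if $K+Q\ge4$, and $\kappa=K+Q+1$ otherwise. Put $r_0=1/6$ if $Q=0$, and $r_0=1/8$ otherwise.

**Theorem 2.** Let $0<\varrho<1$, $0<r\le r_0$ and $q^{1/4-r}\ge\kappa$. Uniformly for $|x_i|=1$ and $|y_j|\le\varrho$,
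$$\mathbb EF=\mathcal R+O\Big(X^{-\frac{2r}{1+2r}+\varepsilon}+\big(2^K(1-\varrho)^{-Q}\big)^dX^{-\frac12+\varepsilon}\Big).$$

Taking $Q=0$, and $r$ either small or equal to $1/6$, gives the following.

**Corollary 3.** Let $K\ge4$. The conjectured formula for $\mathbb EL(\frac12,\chi_D)^K$ holds with a power saving for every odd $q>4^K$. If $q\ge\max(16^K,K^{12})$, the error is $O(X^{-1/4+\varepsilon})$.

A secondary term of order $X^{-1/4}$, up to logarithms, is known for $K=3$ [D] and conjectured for $K\ge4$ [DT].

### 1.4 Inputs

Let $V$ be the reduced Burau representation of the braid group $B_d$ at $-1$. Its image is Zariski dense in $\mathrm{Sp}_{2g}$ (A'Campo). For a partition $\lambda$ with $l(\lambda)\le g$ parts, let $V_\lambda$ be the corresponding irreducible representation and $\mathrm{sp}_\lambda$ its character. Put $t_\lambda=\mathbb E\,\mathrm{sp}_\lambda(\Theta_D)$. We use three results.

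**(I1)** The trace formula, Deligne's bounds and comparison with topology give (see [BDPW, §11.3])
$$|t_\lambda|\le(1-1/q)^{-1}\sum_{k\le d}q^{-k/2}\dim H_k(B_d,V_\lambda).$$

**(I2)** [MPPRW, Prop. 1.5] If $d\ge34k+35$, then $\dim H_k(B_d,V_\lambda)$ equals its stable value $b_k(\lambda)$, for every $\lambda$.

**(I3)** The stable homology formula of [BDPW, §1.1] gives
$$\sum_{k,\lambda}b_k(\lambda)(-z)^ks_{\lambda'}=\operatorname{Exp}\Big(z^{-1}\operatorname{Log}\Big(1+z+\sum_{j\ge1}h_{2j}z^j\Big)-1-h_2\Big).$$
It is stated there for Schur functors. Littlewood's branching rule accounts for the term $-h_2$. Here $\operatorname{Exp}f=\exp\sum_m\psi_mf/m$ and $\operatorname{Log}f=\sum_m\mu(m)\log(\psi_mf)/m$, where $\psi_m$ raises every variable to the $m$-th power.

The reduction to symplectic characters follows [BDPW, W]. Section 3 uses the dual-square method of Soundararajan, Florea and [BFK]. Section 4 builds on three ideas:

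* the shuffle-algebra description of braid homology [ETW];
* Lyndon bases for braided Hopf algebras (Kharchenko, Rosso, Ufer), and degeneration to skew polynomial rings as in Ginzburg–Kumar;
* tensor products of periodic complexes, as in Benson–Carlson.

Ma [Ma] improves stability slopes for Hurwitz spaces using a different filtration.

Implied constants may depend on all fixed parameters, but not on $g,N,k,\lambda$ or multidegrees. The letter $C$ denotes such a constant.

## 2. Symplectic characters

We use standard facts about symmetric functions and symplectic characters [Mac, KT].

Call $\lambda$ *admissible* if $\lambda_{Q+1}\le K$. Let $S_\lambda=(-1)^{|\lambda|}s_{\lambda'}[x-y]$ be the supersymmetric Schur function. It vanishes unless $\lambda$ is admissible. The sum of the absolute values of its coefficients is $O((1+|\lambda|)^C)$.

The coefficient of $F$ in multidegree $\mathbf n\in\mathbb N^{K+Q}$ is, up to sign, the character of
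$$V(\mathbf n)=\bigotimes_{i\le K}\wedge^{n_i}V\otimes\bigotimes_{i>K}\operatorname{Sym}^{n_i}V.$$
Each constituent $V_\lambda$ has $\lambda$ admissible and $|\lambda|\le|\mathbf n|$. This follows from Pieri's rule, since the Schur functor of $V$ indexed by $\nu$ contains only $V_\lambda$ with $\lambda\subset\nu$. Moreover, uniformly in $g$,
$$V(\mathbf n)\text{ has }O((1+|\mathbf n|)^C)\text{ irreducible constituents.}\tag{1}$$
Indeed, by the first fundamental theorem of invariant theory, $\operatorname{End}_{\mathrm{Sp}}V(\mathbf n)$ is spanned by monomials of degree $|\mathbf n|$ in boundedly many contractions.

Littlewood's identity reads
$$F=G\sum_\lambda S_\lambda\,\mathrm{sp}_\lambda,\tag{2}$$
with universal characters when $l(\lambda)>g$.

For admissible $\lambda$ put $\nu_j=\max(\lambda_j-K,0)$, and define
$$\Xi_\lambda(\Phi)=\pm\big[x_1^{\lambda_1'}\cdots x_K^{\lambda_K'}y^\nu\big]\,\Gamma\Phi,\qquad \Gamma=\frac{\prod_{i<j}(1-x_j/x_i)\prod_{i<j}(1-y_j/y_i)}{\prod_{i,j}(1-y_j/x_i)}.$$
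The coefficient is taken on a torus with $|y_j|<|x_i|$ for all $i,j$. With the appropriate sign, $\Xi_\lambda(S_\mu)=\delta_{\lambda\mu}$. To see this, build $s_{\lambda'}$ by applying $K$ Bernstein operators to $s_{\nu'}=\det(e_{\nu_i-i+j})$.

On power series, $\Xi_\lambda$ is a combination of coefficients of total degree $|\lambda|$, with total weight $O((1+|\lambda|)^C)$. By (2),
$$t_\lambda=\Xi_\lambda(\mathbb EF/G).$$

**Lemma 4.** The product $\mathcal A$ converges absolutely and locally uniformly in each of two regions:

* all variables have modulus less than $q^{1/4}$;
* one $x_i$ has modulus less than $q^{1/2}$, and the other variables have modulus at most $1$.

We have $\mathcal A=\sum A_\lambda S_\lambda$ over admissible $\lambda$, where
$$A_\lambda\ll q^{\varepsilon|\lambda|}\min\big(q^{-|\lambda|/4},q^{-l(\lambda)/2}\big).\tag{3}$$

*Proof.* The functions $1+E_P$ and $G_P$ agree through degree $3$ in $x_P/\sqrt p$ and $y_P/\sqrt p$. This gives the first region.

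For the second, let $a=x_{i,P}/\sqrt p$ satisfy $|a|\le p^{-\eta}$ with $0<\eta\le1/2$. Let $E',O'$ be $E_P,O_P$ with $x_i$ omitted. Then
$$(1+1/p)(1-a^2)\mathcal T_P=(1-a^2)/p+1+E'+aO',$$
$$G_P^{-1}=(1-a^2)\big(1-E'-aO'+O(p^{-1-\eta})\big).$$
Hence $\mathcal T_P/G_P=1+O(p^{-1-\eta})$.

The series $\mathcal A$ is a specialization of a series of symmetric functions. It therefore has the stated expansion, with $A_\lambda=\Xi_\lambda(\mathcal A)$. Cauchy's estimate in the two regions gives (3). (If $K=0$, then $l(\lambda)\leq Q$.) ∎

Let $m_\lambda(x,y)=\int_{\mathrm{USp}(2g)}F\,\mathrm{sp}_\lambda$ and $\mathcal M=\sum_{l(\lambda)\le g}A_\lambda m_\lambda$.

**Lemma 5.** The function $\mathcal R$ is holomorphic for $q^{-1/4}<|x_i|<q^{1/4}$ and $|y_j|<1$. For each $\varepsilon>0$ there is $\delta>0$ such that
$$\mathcal R-\mathcal M\ll_\varrho X^{-1/4+\varepsilon}\qquad\text{for } q^{-\delta}\le|x_i|\le q^\delta,\quad |y_j|\le\varrho<1.$$

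*Proof.* Put $r_\lambda=\sum_Sx_S^{2g}(GS_\lambda)(x^S,y)$, so that $\mathcal R=\sum A_\lambda r_\lambda$. The product of $(x_1\cdots x_K)^{-g}r_\lambda$ with the Weyl denominator of $\mathrm{Sp}_{2K}$ is an anti-invariant Laurent polynomial in $x$. So $r_\lambda$ is itself a Laurent polynomial in $x$.

Apply the maximum principle on a product of annuli $q^{-\delta_i}\le|x_i|\le q^{\delta_i}$ with distinct $\delta_i<1/4$. On the boundary tori the denominators stay away from zero. With (3), this proves holomorphy. It also gives $r_\lambda\ll q^{C\delta(g+|\lambda|)}$ in the stated region. By (1), $m_\lambda$ obeys the same bound.

We claim that $m_\lambda=r_\lambda$ if $l(\lambda)\le g-Q$. For $Q=0$, the dual Cauchy identity gives
$$m_\lambda(x)=(-1)^{|\lambda|}(x_1\cdots x_K)^g\,\mathrm{sp}_{(g-\lambda_K',\dots,g-\lambda'_1)}(x),$$
and the claim is Weyl's character formula.

In general, the symplectic Pieri rule gives
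$$\mathrm{sp}_\lambda\prod_j\det(1-y_j\Theta)^{-1}=\sum_\mu p_{\lambda\mu}(y)\,\mathrm{sp}_\mu .$$
Here $l(\mu)\le l(\lambda)+Q$, and $p_{\lambda\mu}$ is independent of $g\ge l(\lambda)+Q$. Thus $m_\lambda=\sum_Sx_S^{2g}\Phi(x^S,y)$, where
$$\Phi=\sum_\mu p_{\lambda\mu}(y)\,(GS_\mu)(x,0)$$
is a finite sum independent of $g$. Letting $g\to\infty$ coefficientwise and using (2) shows that $\Phi=GS_\lambda$. This proves the claim.

The terms with $l(\lambda)>g-Q$ contribute $O(X^{-1/4+\varepsilon})$ by (3). ∎

It remains to estimate
$$\mathbb EF-\mathcal M=\sum_{l(\lambda)\le g}(t_\lambda-A_\lambda)m_\lambda.\tag{4}$$

## 3. Small partitions

**Proposition 6.** For every odd $q$ and every admissible $\lambda$ with $l(\lambda)\le g$,
$$t_\lambda-A_\lambda\ll q^{\varepsilon(d+|\lambda|)}\big(X^{-1/4}+q^{|\lambda|/2}X^{-1}\big).$$

*Proof.* Fix a small $\delta>0$. Let $\mathbb D_1$ and $\mathbb D_2$ be the polydiscs in $(x,y)$ of radii $q^{-1/2-2\delta}$ and $q^{-2\delta}$.

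Write $F(\Theta_D)=\sum_f\phi(f)(D/f)$. The function $\phi$ is multiplicative, and $\phi(f)$ is homogeneous of degree $\deg f$ in $(x,y)$. The sums of $\phi(P^k)$ over odd $k$ and over even $k\geq2$ are $O_P$ and $E_P$. Put $L_f(t)=\sum_h(h/f)t^{\deg h}$ and
$$Z(t,u)=(1-qu)\sum_f\phi(f)L_f(t)\prod_{P\mid f}(1-u_P)^{-1}.$$
The Euler product over squarefree $D$ gives
$$|\mathcal H|\,\mathbb EF=\sum_{c=0}^g[t^{d-2c}u^c]\,Z(t,u).\tag{5}$$
We first work coefficientwise in $(x,y)$, so that the sums over $f$ are finite. Write (5) as a contour integral with $|u|=q^{-\delta}$, and move $t$ out to $|t|=q^\delta$.

*The diagonal.* The only pole crossed is $t=1/q$, which comes from square $f$. It contributes
$$\sum_{c\le g}q^{d-2c}[u^c]\,(1-qu)\prod_P\Big(1+\frac{(1-1/p)E_P}{1-u_P}\Big).$$
Extending the sum to all $c$ sets $u=q^{-2}$. So this equals $|\mathcal H|\mathcal T+O(X^\delta)$ on $\mathbb D_1$.

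*The dual sum.* Put $\tau=1/(qt)$, and write $f=f_0f_1^2$ with $f_0$ squarefree. The functional equation gives
$$L_f(t)=\gamma_f(t)(\sqrt q\,t)^{\deg f_0}\sum_h\ \sum_{e\mid f,\ (e,f_0)=1}\mu(e)\Big(\frac{he}{f_0}\Big)\tau^{\deg h}t^{\deg e}.$$
Here $\gamma_f=\gamma_1:=(\sqrt q\,t)^{-1}$ for odd $\deg f$. For even $\deg f$, including $f_0=1$, we have $\gamma_f=\gamma_0:=(1-t)/(t(qt-1))$.

For fixed $h$ and $e$, the sum over $f$ without the factor $\gamma_f$ is
$$\prod_{P\mid e}\frac{E_P}{1-u_P}\prod_{P\nmid e}\Big(1+\frac{(he/P)\sqrt p\,t_PO_P+E_P}{1-u_P}\Big).$$
Its even and odd parts in $t$ separate the parities of $\deg f$.

On $\mathbb D_1$ we have $E_P\ll p^{-2}$ and $\sqrt p\,t_PO_P\ll p^{-1/2-\delta}$. If $he$ is not a square, the second product, ordered by degree, converges and is $O(|he|^{\delta/2})$. To see this, estimate trivially for $\deg P\le\log_q\deg(he)$. For larger degrees take logarithms and use Weil's bound $\sum_{\deg P=m}(he/P)\ll\deg(he)q^{m/2}$. Thus nonsquare $he$ contribute $O(X^\delta)$ to (5).

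The remaining terms have $h=e\ell^2$. Summing them prime by prime gives
$$\frac{1-qu}{1-1/(qt^2)}\big(\gamma_0B^{\rm ev}+\gamma_1B^{\rm odd}\big),$$
where $B^{\rm ev}$ and $B^{\rm odd}$ are the even and odd parts in $t$ of
$$B(t,u)=\prod_PB_P,\qquad B_P=1+\frac{(1-\tau_P^2)\sqrt p\,t_PO_P+(1-1/p)E_P}{1-u_P}.$$
Move $t$ in to $|t|=q^{-1/2+\delta}$. There $B$ converges absolutely on $\mathbb D_1$. Extending the sum over $c$ costs $O(X^\delta)$ and sets $u=t^2$. Since $d$ is odd, only the odd part of $\gamma_0$ contributes. We obtain
$$\mathbb EF=\mathcal T+\Phi_1+\Phi_2,$$
where $\Phi_1$ is holomorphic and $O(X^{-1+\delta})$ on $\mathbb D_1$, and
$$\Phi_2=\frac1{2\pi i|\mathcal H|}\oint_{|t|=q^{-1+\delta}}\frac{q(1-qt^2)}{1-q^2t^2}B(t,t^2)\,t^{-d}\,dt .$$
The last move of the contour crosses no pole of any coefficient.

*The Type-I terms.* For $(x,y)\in\mathbb D_2$ and $q^{-1+\delta}\le|t|\le q^{-1/2-\delta}$, we have
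$$B_P=1+t_P\Big(\sum_i x_{i,P}-\sum_j y_{j,P}\Big)+O(p^{-1-\delta}).$$
So $B(t,t^2)$ is $\prod_j(1-qty_j)/\prod_i(1-qtx_i)$ times an absolutely convergent product. In particular $\Phi_2$ is holomorphic on $\mathbb D_2$.

Fix a torus with distinct radii in $[q^{-3\delta},q^{-2\delta}]$ and with $|y_j|<|x_i|$. Move $t$ out to $|t|=q^{-1/2-\delta}$, crossing the poles $t=1/(qx_i)$.

At such a pole put $a=x_{i,P}/\sqrt p$ and $a'=1/(pa)$. Then $\sqrt p\,t_P=a'$, $\tau_P^2=a/a'$ and $u_P=a'^2/p$. Using $1-aa'\pm(a'-a)=(1\mp a)(1\pm a')$, we get
$$(1-a'^2/p)B_P=(1-a'^2)(1+1/p)\,\mathcal T_P(x^{\{i\}},y).$$
Hence the value of $(1-qtx_i)B$ at the pole is
$$(1-1/q)\frac{1-x_i^{-2}}{1-x_i^{-2}/q}\,\mathcal T(x^{\{i\}},y).$$
Since $|\mathcal H|=X(1-1/q)$, on our torus we have
$$\Phi_2=\sum_ix_i^{2g}\,\mathcal T(x^{\{i\}},y)+O(X^{-1/2+\delta}).$$

Now divide by $G$ and apply $\Xi_\lambda$. The term $\mathcal T$ gives $A_\lambda$. The term $\Phi_1$ and the error in $\Phi_2$ are acceptable by Cauchy's estimate. For the $i$-th Type-I term, note that
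$$\frac{G(x^{\{i\}},y)}{G(x,y)}=-x_i^2\prod_j\frac{1-y_j/x_i}{1-x_iy_j}\prod_{k\ne i}\frac{1-x_ix_k}{1-x_k/x_i}.$$
Its product with $\Gamma$ has no pole in $0<|x_i|<1$. By Lemma 4 we may therefore move $x_i$ alone to radius $q^{-1/2+\delta}$. As $\lambda_i'\le g$, this term is $O(q^{-(1/2-\delta)g+3\delta|\lambda|})$. ∎

## 4. Betti numbers

Fix $\beta_1,\dots,\beta_{K+Q}\in(0,1]$ with $\beta_i<1$ for $i>K$. Fix also
$$\omega\ge w:=\prod_{i\le K}(1+\beta_i)\prod_{i>K}(1-\beta_i)^{-1}.$$

**Theorem 7.** If $V_\lambda$ occurs in $V(\mathbf n)$ and $0\le k\le d$, then
$$\dim H_k(B_d,V_\lambda)\ll q^{\varepsilon d}\beta^{-\mathbf n}\omega^{2k-d}+(d+|\mathbf n|)^C\max b_{k'}(\mu).$$
The maximum is over $k\le k'\le k+C$ and admissible $\mu$ with $|\lambda|\le|\mu|\le C(d+|\mathbf n|)$.

### 4.1 The cobar complex

We work with complex super vector spaces and the Koszul sign rule. Let $U$ have odd basis vectors $u_1,\dots,u_K$ and even basis vectors $u_{K+1},\dots,u_{K+Q}$. The monomials of $W=\operatorname{Sym}U$ are called *letters*. We identify a letter $a$ with its multidegree, so that $\sum_a\beta^a=w$.

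Let $B_n$ act on $\mathbb C^n$ by
$$\sigma_ie_i=2e_i+e_{i+1},\qquad\sigma_ie_{i+1}=-e_i,$$
fixing the other basis vectors. This action fixes the vector $\sum e_i$ and the functional $e_i\mapsto(-1)^{i-1}$. For $n=d$ it is $V\oplus\mathbb C$.

Put $T_n=\operatorname{Sym}(U\otimes\mathbb C^n)=W^{\otimes n}$. Its basis consists of the words of length $n$. For $v\in\mathbb C^n$, write $a(v)$ for the monomial $a$ in the elements $u_i\otimes v$. Then
$$\sigma(a\otimes b)=a(2e_1+e_2)\,b(-e_1).\tag{6}$$
One term of (6) is $\pm b\otimes a$, which we call *pure*. In every other term, $a$ *gives* a nonconstant monomial factor to $b$.

Make $T=\bigoplus T_n$ the tensor bialgebra with braiding $-\sigma$ and with $W$ primitive. Its coproduct $\Delta$ sums over subsets of the positions in a word, moving the chosen letters to the left by $-\sigma$.

For a left comodule $Y$, let $\Omega(Y)=\bigoplus_iT_{>0}^{\otimes i}\otimes Y$ be the cobar complex, graded cohomologically by $i$. The length $n$ part of $\Omega(\mathbb C)$ has one copy of $T_n$ for each composition of $n$. It is the Salvetti, or Fox–Neuwirth, complex of $B_n$ with coefficients in $T_n$ [Sa, ETW]. Thus its $H^{n-k}$ is $H_k(B_n,T_n)$. The same holds with $T_n$ replaced by any $B_n$-submodule.

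### 4.2 Some comodules

A *block* is a super vector space graded by an integer length and by multidegree, with supercommuting locally nilpotent operators $\partial_i$. The operator $\partial_i$ has the parity of $u_i$, preserves length, and lowers the multidegree by that of $u_i$. On a tensor product of blocks put
$$\partial_i=\partial_i\otimes1+(-1)^{\rm len}\otimes\partial_i.$$
With length $1$ and $\partial_i=\partial/\partial u_i$, the space $W$ is a block. So is $T$. The $\partial_i$ on $T_n$ come from the invariant functional, so they commute with $B_n$.

Let $\hat u_i$ be multiplication by $u_i\otimes\sum e_j$ on $T_n$. It also commutes with $B_n$. For a block $Y$ define $c_Y:Y\otimes T\to T\otimes Y$ by
$$c_Y(v\otimes\xi)=(-1)^{\operatorname{len}v\,(\operatorname{len}\xi+\deg\xi)}\exp\Big(2\sum_i\hat u_i\otimes\partial_i\Big)\operatorname{flip}(v\otimes\xi),$$
where $\deg$ is total degree in the $u_i$.

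The formula shows that $c_Y$ is natural in $Y$ and commutes with $\Delta$. It also shows that crossing a tensor product, in either argument, is the composite of the two crossings. By (6), $c_W=-\sigma$ on $W\otimes W$, so $c_T$ is the braiding of $T$.

These are the identities needed for the usual tensor product of comodules over a braided bialgebra. Explicitly, suppose the coaction $\delta_Y$ is a map of blocks and $Y'$ is any comodule. Then $Y\otimes Y'$ is a comodule, functorially in both factors, under
$$(\mathrm{mult}\otimes1\otimes1)(1\otimes c_Y\otimes1)(\delta_Y\otimes\delta_{Y'}).\tag{7}$$

For a letter $a$, let $\theta_a$ be an invertible symbol of length $1$, with the parity and multidegree of $a$. For $s\in\mathbb Z$, let $W\theta_a^s$ be a copy of $W$, regarded as a block of length $s$. Define
$$Y_a^s=W\theta_a^s\oplus W\theta_a^{s-1}.$$
Give the second summand the trivial coaction. On the first put
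$$\delta(v\theta_a^s)=1\otimes v\theta_a^s+v(-e_2)\,a(e_1+e_2)\,\theta_a^{s-1}.\tag{8}$$
The last term lies in $T_1\otimes W\theta_a^{s-1}$.

This coaction is coassociative because $T_1$ is primitive. It is a map of blocks because the invariant functional takes the value $1$ on $-e_2$ and $0$ on $e_1+e_2$.

We say that (8) *emits* a letter. Its pure term is $\pm a\otimes v\theta_a^{s-1}$. In its other terms the emitted letter is a proper divisor of $a$.

### 4.3 A filtration by words

Totally order the letters so that a proper divisor of a letter is **larger** than that letter. Order words lexicographically. For a word $l$, let $\chi(l)=\pm1$ be the coefficient of the pure term when $l$ crosses itself under $-\sigma$.

Let $a_1>\dots>a_J$ be all the letters with $\chi(a)=-1$ and $\beta^a\omega>1$. There are finitely many. Write $\theta_j=\theta_{a_j}$.

**Lemma 8.** Let $Y=Y_{a_1}^{s_1}\otimes\dots\otimes Y_{a_J}^{s_J}$. In length $n+\sum(s_j-1)$ and multidegree $\mathbf m+\sum(s_j-1)a_j$, we have
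$$\dim H^i\Omega(Y)\ll q^{\varepsilon n}\beta^{-\mathbf m}\omega^{n-2i},$$
uniformly in $i,n,\mathbf m$ and the $s_j$.

*Proof. Step 1: the filtration.* For each $j$ adjoin new letters $\langle j,v\rangle$, one for each monomial $v\in W$. Place them immediately above $a_j$, ordered among themselves like the $v$. To a basis vector $\eta=\bigotimes_jv_j\theta_j^{s_j-1+\epsilon_j}$ of $Y$, with $\epsilon_j\in\{0,1\}$, attach the strictly decreasing word
$$[\eta]=\langle1,v_1\rangle a_1^{\epsilon_1}\cdots\langle J,v_J\rangle a_J^{\epsilon_J}.$$

Let $\xi\star\zeta$ be the largest shuffle of two words. This operation is associative and commutative. It is strictly increasing in each argument among words of a given length. Define the *key* of $\xi_1\otimes\dots\otimes\xi_i\otimes\eta$ to be $\xi_1\star\dots\star\xi_i\star[\eta]$. We claim that the differential never lowers the key, and that impure terms raise it.

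Take a term $\xi'\otimes\xi''$ of $\Delta\xi$. Returning its letters to their original positions gives a shuffle $\tilde\xi$ of $\xi'$ and $\xi''$. For a pure term, $\tilde\xi=\xi$. Otherwise, (6) shows that factors pass only from earlier positions to later ones. The first position involved therefore gives and does not receive. Its letter becomes larger, and $\xi'\star\xi''\ge\tilde\xi>\xi$.

Now take a term $\xi\otimes\eta'$ of the coaction on $\eta$. By (7), some tensor factors emit letters. These cross the earlier tensor factors and may receive monomial factors from them. If everything is pure, then $\xi\star[\eta']=[\eta]$.

Otherwise let $j$ be the first index at which either the emission is impure or the $j$-th tensor factor gives something. A letter emitted at an index at most $j$ receives nothing. So we can shuffle $\xi$ and $[\eta']$ to agree with $[\eta]$ before the letter $\langle j,v_j\rangle$. There are two cases.

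* If the emission at $j$ is impure, place the emitted letter next. It is a proper divisor of $a_j$, so it exceeds $\langle j,v_j\rangle$.
* If not, the new monomial $v'_j$ properly divides $v_j$. Place $\langle j,v_j'\rangle$ next; it exceeds $\langle j,v_j\rangle$.

In both cases $\xi\star[\eta']>[\eta]$. This proves the claim.

The complex is finite-dimensional in each length and multidegree. It therefore suffices to bound the cohomology of the associated graded complex.

*Step 2: the graded complex.* Its graded dual is the bar complex computing $\operatorname{Tor}^{\mathfrak A}(\mathbb C,(\operatorname{gr}Y)^*)$. Here $\mathfrak A$ has the ordinary words as a basis. The product $\xi\cdot\zeta$ is $\xi\star\zeta$ multiplied by the signed number of shuffles producing that word.

We use Radford's theorem [Re, Theorem 6.1]. The largest shuffle of a collection of Lyndon words is their concatenation in nonincreasing order, and it arises only by permuting equal words as blocks.

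It follows that powers of distinct Lyndon words commute up to sign in $\mathfrak A$, and that their product is their sorted concatenation up to sign. For concatenation powers of a single Lyndon word $l$,
$$l^i\cdot l^j=\binom{i+j}{i}_{\chi(l)}l^{i+j},$$
with a Gaussian binomial coefficient. If $\chi(l)=1$, these powers span the polynomial ring on $l$. If $\chi(l)=-1$, they span the tensor product of the exterior algebra on $l$ and the polynomial ring on the word $ll$.

By unique Lyndon factorization, $\mathfrak A$ is a sign-twisted tensor product of polynomial and exterior algebras, whose generators are distinct words.

Let $\mathfrak A'$ be the subalgebra on all generators except the exterior generators $a_1,\dots,a_J$. The graded coaction fixes $(v_1,\dots,v_J)$ and emits each subword of $a_1^{\epsilon_1}\cdots a_J^{\epsilon_J}$ with coefficient $\pm1$. Thus $(\operatorname{gr}Y)^*$ is a direct sum, over $(v_1,\dots,v_J)$, of copies of $\mathfrak A\otimes_{\mathfrak A'}\mathbb C$. Each copy is generated at $\epsilon=0$.

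Since $\mathfrak A$ is free over $\mathfrak A'$, each copy contributes $\operatorname{Tor}^{\mathfrak A'}(\mathbb C,\mathbb C)$.

*Step 3: counting.* Give a class of Tor-degree $i$, length $n$ and multidegree $\mathbf m$ the weight $q^{-\varepsilon n}\beta^{\mathbf m}\omega^{2i-n}$. A generator $\gamma$ of length $n$ and multidegree $\mathbf m$ has weight $z_\gamma=q^{-\varepsilon n}\beta^{\mathbf m}\omega^{2-n}$. By the Koszul resolution, the total weight of all classes is
$$w^J\prod_{\gamma\text{ polynomial}}(1+z_\gamma)\prod_{\gamma\text{ exterior}}(1-z_\gamma)^{-1},$$
where $\gamma$ runs over the generators of $\mathfrak A'$.

We have $\sum z_\gamma\le\omega^2\sum_{n\geq1}(q^{-\varepsilon}w/\omega)^n<\infty$. Every exterior generator of $\mathfrak A'$ has $z_\gamma\le q^{-\varepsilon}$. For length at least $2$ this is clear, and for length $1$ it follows from the choice of the $a_j$. So the total weight is finite, which proves the lemma. ∎

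### 4.4 Proof of Theorem 7

Choose a copy $\mathcal N_d\subset T_d$ of $V_\lambda$ in multidegree $\mathbf n$. It is a direct summand. Put $\mathcal N_n=0$ for $n<d$, and
$$\mathcal N_n=\mathbb C[B_n]\,\big(\mathcal N_d\otimes W^{\otimes(n-d)}\big)\qquad(n\ge d).$$
Replacing each copy of $T_n$ by $\mathcal N_n$ defines a subcomplex $\Omega_{\mathcal N}(Y)\subset\Omega(Y)$. The functor $\Omega_{\mathcal N}$ is exact.

For odd $n$, the module $\mathcal N_n$ is a sum of modules $V_\mu$ with $\mu$ admissible. It is generated by a $V_\lambda$-isotypic $B_d$-module, so each such $V_\mu$ contains $V_\lambda$ on restriction to $B_d$. That restriction lies in $(V\oplus\text{trivial})^{\otimes|\mu|}$. Therefore
$$|\mu|\ge|\lambda|.\tag{9}$$

Let $m=34(d+J+1)$, an even number. For each $a=a_j$, form the complex
$$Y_a^{1-m}\to\dots\to Y_a^{-1}\to Y_a^0,$$
with $Y_a^{-\nu}$ in homological degree $\nu$. Each map is the projection onto a common summand $W\theta_a^s$ followed by its inclusion. The homology is $W\theta_a^0$ in degree $0$ and $W\theta_a^{-m}$ in degree $m-1$.

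Let $\mathcal K$ be the tensor product of these $J$ complexes, and put $\Pi=\bigotimes_jW\theta_j^0$. By the Künneth formula, the homology of $\mathcal K$ consists of the trivial comodules
$$\Pi\prod_{j\in S}\theta_j^{-m}\quad\text{in degree }|S|(m-1),\qquad S\subset\{1,\dots,J\}.$$
Let $\mathcal K'$ be the kernel of $\mathcal K\to\Pi$. Its homology consists of the terms with $S\ne\emptyset$.

Apply $\Omega$ and $\Omega_{\mathcal N}$, take total complexes, and restrict to length $d$ and multidegree $\mathbf n$. The space $H=H_k(B_d,\mathcal N_d)\otimes1$ lies in $H^{d-k}\Omega_{\mathcal N}(\Pi)$. It injects into $H^{d-k}\Omega(\Pi)$, because $\mathcal N_d$ is a summand of $T_d$.

An element of $H$ killed by the connecting map lifts to $H^{d-k}\Omega_{\mathcal N}(\mathcal K)$. Its image in $H^{d-k}\Omega(\Pi)$ therefore comes from $H^{d-k}\Omega(\mathcal K)$. Hence
$$\dim H\le\dim H^{d-k}\Omega(\mathcal K)+\dim H^{d-k+1}\Omega_{\mathcal N}(\mathcal K').\tag{10}$$

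For the first term, apply Lemma 8 to each term $\bigotimes_jY_{a_j}^{-\nu_j}$ of $\mathcal K$. The relevant parameters are
$$n=d+|\nu|+J,\qquad i=d-k+|\nu|,\qquad\mathbf m=\mathbf n+\sum_j(\nu_j+1)a_j.$$
So the first term of (10) is
$$\ll q^{\varepsilon d}\beta^{-\mathbf n}\omega^{2k-d}\sum_{\nu\in\mathbb N^J}\prod_j\Big(\frac{q^\varepsilon}{\beta^{a_j}\omega}\Big)^{\nu_j}.$$
The sum converges for small $\varepsilon$, because $\beta^{a_j}\omega>1$. This bound does not depend on $m$.

For the second term, filter $\mathcal K'$ by its homology. The piece indexed by $S\ne\emptyset$ contributes at most the dimension of
$$H_{k+|S|-1}\big(B_{d+|S|m},\,\mathcal N_{d+|S|m}\big)\otimes\Pi$$
in multidegree $\mathbf n+m\sum_{j\in S}a_j$. The number of strands is odd, and (I2) applies by the choice of $m$. Now (1) and (9) give the second term in the theorem. ∎

## 5. Large partitions

From now on assume $0<r<r_0$ and $q^{1/4-r}\ge\kappa$.

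**Lemma 9.** For admissible $\lambda$, we have $b_k(\lambda)\ll(1+|\lambda|)^Cq^{k/2-r|\lambda|}$.

*Proof.* Specialize (I3) at $x-y$. Give $z$ weight $q^{-1/2}$, and give each $x_i$ and $y_j$ weight $q^r$. Use the corresponding weighted $\ell^1$ norm on power series. It suffices to show that the series in (I3) has finite norm, since we can then apply $\Xi_\lambda$.

Put $s=q^{r-1/4}\le1/\kappa$ and $f=z+\sum_{j\ge1}h_{2j}[x-y]z^j$. Then
$$\|f\|\le s^2+\tfrac12\big((1-s)^{-K-Q}+(1+s)^{-K-Q}\big)-1<1.$$
For $K+Q\ge4$ the middle expression is at most $\frac1{16}+\frac12((4/3)^4+(4/5)^4)-1<0.85$. For $K+Q\le3$ it is less than $0.6$.

Every monomial of $f$ has weight at most $s^2$, so $\|\psi_mf\|\le s^{2m-2}\|f\|$. Hence the argument $\sum_{j\ge1}c_jz^j$ of $\operatorname{Exp}$ has finite norm.

By the same estimate for $\psi_m$, the Exp of a series of finite norm has finite norm, provided its monomials have weights bounded by a constant less than $1$. Since $\deg c_j\le2j+2$, the monomials of $c_jz^j$ have weight at most $q^{2r}s^{2j}$. This is at most $q^{4r-1/2}$, which is less than $1$ if $r<1/8$.

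If $Q=0$ and $r<1/6$, the terms with $j\ge2$ have weight at most $q^{6r-1}<1$. The remaining coefficient is
$$c_1=h_4-h_2[1+h_2]=-1-h_2-s_{(2,2)}.$$
As a polynomial in $x$ it has nonpositive integer coefficients. So $\operatorname{Exp}(c_1z)$ is a polynomial, and the norm is again finite. ∎

**Proposition 10.** Take $\beta$ and $w$ as in §4, and let $\omega=\max(w,q^{1/4})$. If $V_\lambda$ occurs in $V(\mathbf n)$, then
$$t_\lambda-A_\lambda\ll q^{\varepsilon(d+|\mathbf n|)}\Big(X^{-\frac{2r}{1+2r}}+\beta^{-\mathbf n}\omega^dX^{-1/2}\Big).\tag{11}$$

*Proof.* If $|\lambda|\le2d/(1+2r)$, use Proposition 6, noting that $2r/(1+2r)\le1/4$.

Otherwise $q^{-r|\lambda|}\le X^{-2r/(1+2r)}$, so (3) bounds $A_\lambda$ acceptably. By (I1), Theorem 7 and Lemma 9,
$$t_\lambda\ll q^{\varepsilon(d+|\mathbf n|)}\Big(q^{-r|\lambda|}+\beta^{-\mathbf n}\sum_{k\le d}\omega^{2k-d}q^{-k/2}\Big).$$
Since $\omega^2\ge\sqrt q$, the largest summand is $\omega^dX^{-1/2}$. ∎

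By (1) and (4), the coefficient of $\mathbb EF-\mathcal M$ in multidegree $\mathbf n$ also satisfies the bound (11). For every odd $q$, it also satisfies the bound of Proposition 6 with $|\mathbf n|$ in place of $|\lambda|$.

## 6. Proofs of the main theorems

**Proof of Theorem 2.** The factor $X^\varepsilon$ lets us assume $r<r_0$. Take $\beta_i=1$ for $i\le K$. For $i>K$ take $\beta_i=\varrho'$, slightly larger than $\varrho$. Then $w=2^K(1-\varrho')^{-Q}$, and
$$\omega^dX^{-1/2}\le X^{-1/4}+w^dX^{-1/2}.$$
The series $\mathbb EF-\mathcal M$ has degree at most $2g$ in each $x_i$. Sum the coefficient bounds (11) at $|x_i|=1$, $|y_j|\le\varrho$. The sum over the $y$-degrees converges once the $\varepsilon$ in (11) is small enough that $q^\varepsilon\varrho<\varrho'$. Choosing $\varrho'$ close to $\varrho$ and applying Lemma 5 finishes the proof. ∎

**Proof of Theorem 1.** Take $K=Q=n$. Move the contour in $\mathcal I_N$ to a fixed radius just below $1$. Lemma 5 and Cauchy's estimate for derivatives give
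$$\mathcal I_N(\mathcal R-\mathcal M)\ll X^{-1/4}(Xq^N)^\varepsilon.$$
The quantity $\mathcal I_N(\mathbb EF-\mathcal M)$ is a combination of the coefficients with $|\mathbf n|\le N$, of total weight $O(q^{\varepsilon N})$. Proposition 6 now gives (a).

Part (b) follows from (a) if $\sigma_n(q)\le2$. So suppose $\sigma_n(q)>2$. Then for some $\varrho\in(0,1)$,
$$\sqrt q>\varrho^{-2}\Big(\frac{1+\varrho}{1-\varrho}\Big)^n\ge\varrho^{-2}e^{2n\varrho}\ge(en)^2.$$
For $n\ge2$ this gives $q^{1/4}>2n=\kappa$. For $n=1$, the second expression has minimum $((1+\sqrt5)/2)^5>9$, so $q^{1/4}>3=\kappa$. Thus Proposition 10 applies with some $r>0$.

Since $\sigma<\sigma_n(q)$, we can choose $\varrho$ so that, with every $\beta_i=\varrho$,
$$\varrho^{-\sigma}\omega<\sqrt q .$$
For $|\mathbf n|\le N\le\sigma d$ and small $\varepsilon$, both terms of (11) then decay as a fixed power of $X$. This proves (b). ∎
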